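\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\rr}{\mathbb R}
\newcommand{\qq}{\mathbb Q}
\newcommand{\zz}{\mathbb Z}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Rc}{\mathcal R}
\newcommand{\af}{\mathfrak a}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}\newcommand{\dd}{\partial}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\begin{center}
{\large ON THE EXISTENCE OF FOLIATIONS OF CODIMENSION TWO}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 1cm

\begin{abstract}
We prove that a plane field of codimension two on a closed manifold of any dimension is homotopic to a smooth foliation if and only if the square of the first Pontrjagin class of its normal bundle vanishes in real cohomology. Bott's obstruction is therefore the only one. The proof uses infinite diagonal matrices of diffeomorphisms to turn rapidly convergent series of chains into finite cycles.
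\end{abstract}

\vskip 1cm
\noindent{\bf MSC2020:} 57R30, 57R32, 58D05\\

\noindent{\bf Keywords:} foliations, Haefliger structures, diffeomorphism groups.

\section{Introduction}

Thurston proved that every hyperplane field on a closed manifold is homotopic to the tangent field of a smooth foliation \cite{T3}. This fails in codimension two, where Bott \cite{B} showed that the normal bundle $\nu$ of a foliation satisfies
\begin{equation}
p_1(\nu)^2=0\quad\mbox{in } H^8(M;\rr)\ .\label{bott}
\end{equation}
By \cite{T2}, a plane field of codimension two is homotopic to a foliation exactly when the classifying map of $\nu$ lifts to Haefliger's space $B\Gamma_2$. The homotopy fibre $F$ of $B\Gamma_2\to BO_2$ is 3-connected \cite{H,T1}. This settles the problem up to dimension 4, or 5 if $\nu$ is oriented, but in general the obstruction groups involve all the homotopy groups of $F$. Already on $\cp^3$, where (\ref{bott}) is automatic, the question contains the problem about the cube of the Euler class discussed in \cite{KM,N,Hu}.\\

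In this paper we show that (\ref{bott}) is sufficient on all closed manifolds (Theorem 3). There is no restriction on the dimension and no orientability assumption.\\

In Perrot's study of gravitational anomalies \cite{P}, the equivariant Pontrjagin class of a discrete group of diffeomorphisms is evaluated on an explicit cycle. Two devices used there resemble ours. One is to pass to {\it matrices} of diffeomorphisms when the group itself is too small. The other is to regard a path of transformations as a single diffeomorphism fibred over the parameter. Our matrices are infinite and diagonal, and fibred diffeomorphisms serve to rearrange their entries.

Several other ingredients have a history. Infinite repetition is due to Mather \cite{M1}. Sergeraert \cite{Se} and Tsuboi \cite{Ts} used its rapidly convergent form in dimension one, the latter together with rational approximation. Our iteration is of Nash-Moser type. Its linear part adapts the localization on the diagonal of Gelfand-Fuchs \cite{GF}, and is close to the computations of central extensions in \cite{Sk,Z}. Finite rotation groups were applied to $B\Gamma_q$ by Bott-Heitsch \cite{BH}.\\

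Section 2 defines the sum of an infinite cycle of diffeomorphisms of the plane. Section 3 treats the linearized problem, and section 4 the iteration, which gives the information we need on $\pi_4(F)$ and $\pi_5(F)$. In the last section we show that the higher homotopy groups of $F$, whatever they are, give no obstruction.

\section{Diagonal matrices of diffeomorphisms}

\subsection{Rapid families}

Let $G$ be the group of compactly supported smooth diffeomorphisms of $\rr^2$, made discrete, and let $\rho(x,y)=(x,-y)$. We write $\|g\|_r$ for the $C^r$-norm of $g-\id$ and call $\|g\|_0$ the {\it size} of $g$. The chain rule and interpolation give constants $k_r$, independent of $N$, such that
\begin{equation}
\|g_1^{\pm1}\cdots g_N^{\pm1}\|_r\le k_r\sum\|g_i\|_r\ ,\qquad \|e^X\|_r\le k_r\|X\|_r\ ,\label{tame}
\end{equation}
when $\sum\|g_i\|_1$ and $\|X\|_1$ are at most $1/10$.

Group homology has integer coefficients. We use the bar complex with the direct summand coming from the trivial group removed. The {\it mass} of a chain is its $\ell^1$-norm. The conjugate of a chain $c$ by $g$ is written $gc$, and $g\times c$ is the usual prism:
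$$\dd(g\times c)+g\times\dd c=(g-1)c\ .$$
If $w$ is a cycle, a universal formula gives a homology
\begin{equation}
(gg')\times w\sim g\times g'w+g'\times w\ .\label{prism}
\end{equation}

A countable family of numbers $\delta_k\ge0$ is {\it rapid} if $\sum\delta_k^\alpha<\infty$ for all $\alpha>0$. A family $g=(g_k)$ in $G$ is rapid if its supports are uniformly bounded and each $(\|g_k\|_r)$ is rapid. We write $g=O(\delta^\infty)$ if $\|g_k\|_r=O(\delta_k^A)$ for all $r,A$. By a diagonal argument, finitely many rapid families are $O(\delta^\infty)$ for some positive rapid $\delta$.

A rapid family is {\it thin} if $g_k$ is supported in the strip $|y|\le\delta_k$, with $\delta$ rapid. Taylor's formula then gives $g=O(\delta^\infty)$. We also need a second version of this notion, with discs of radius $\delta_k$ about the origin in place of strips. In either version, $\Hc_K$ denotes the group of thin families indexed by $K$; these are our diagonal matrices. If $K$ is a point, $\Hc_K=G$. We put $D(x,y)=(x,y/2)$ in the strip version and $D(x,y)=(x/2,y/2)$ in the disc version. Statements apply to both versions unless one is specified.

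\subsection{Commutators}

In any group one has
\begin{equation}
h^Nth^{-N}=P^{-1}t\,hPh^{-1}\ ,\qquad P=\prod_{i=0}^{N-1}h^ith^{-i}\ .\label{carry}
\end{equation}
We use it to prove the following.\\

\noindent(C) {\it Let $f$ be a rapid family which is $O(\eta^\infty)$, with $\eta$ positive and rapid. Suppose that $f_k$ is isotopic to $1$ with support in $S_k$. Then $f$ is a finite product of commutators of rapid families supported in the $\eta_k$-neighbourhoods of the $S_k$.}\\

Thurston's perfectness theorem \cite{T1} takes care of any finite set of indices. Cutting off $f_k-\id$, we write $f$ as a finite product of families which are $O(\eta^\infty)$, each supported in well separated squares whose side is a small fixed multiple of $\eta_k$. Rescale each square to the unit square. By \cite{HRT}, Proposition 2, a diffeomorphism supported there and close to 1 equals $\prod_{i=1}^6[t_i,e^{X_i}]$. Here the $X_i$ are fixed compactly supported fields, and the $t_i$ depend smoothly on the diffeomorphism and equal 1 at 1. Smooth maps are locally Lipschitz along bounded sets, so our $t_i$ have bounded supports and are $O(\eta^\infty)$. Now apply (\ref{carry}) to $t=t_i^{-1}$ and $h=e^{X_i/N}$, choosing $N=N_k$ so that both $1/N$ and $N\|t\|_r$ are $O(\eta^\infty)$. By (\ref{tame}), $h$ and $P$ are $O(\eta^\infty)$, and they remain so after scaling back. This proves (C).

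In particular $\Hc_J$ is perfect. By the K\"unneth formula, any of its homology classes of degree at most 3 comes from a primitive class $a$ of a finitely generated subgroup $\Lambda$. For commuting homomorphisms $f,f'$ on $\Lambda$ we then have $(ff')_*a=f_*a+f'_*a$. All homology groups in the rest of this section have degree at most 3.

\subsection{Paths as fibred diffeomorphisms}

Let $f_0:\Lambda\to\Hc_K$ be a homomorphism and $h\in\Hc_K$. Suppose that the images of the support of $f_0(\Lambda)$ under $1,h,\dots,h^N$ are disjoint, and that $W=\prod_{i<N}h^if_0h^{-i}$ takes values in $\Hc_K$. With $f_1=h^Nf_0h^{-N}$ we get
\begin{equation}
f_0\cdot hWh^{-1}=W\cdot f_1\ ,\qquad\mbox{hence}\qquad f_{0*}a=f_{1*}a\ .\label{wire}
\end{equation}
The integer $N$ may depend on the index and on the piece of the support.

Let $\delta$ bound the widths of the supports of $\Lambda$. Choose a rapid $\ell$ with $\delta=O(\ell^\infty)$, and take $N=\lceil\delta^{-1/2}\rceil$. Let $B_k$ be linear vector fields of norm at most $1/10$, diagonal in the strip version. Cut off $\ell\dd_y+B$ outside a region of width $O(\ell)$, and let $h$ be its flow at time $1/N$. Thus the coordinate $y$ records the parameter along the path $e^{tB}$. We have $\|h\|_r=O(\ell^{-r}\delta^{1/2})$, and each step raises the support by about $\ell/N\gg\delta$. So (\ref{wire}) applies. Finitely many indices may be ignored, since on them the conjugations are realized by elements of $G$. The map $h^N$ is $e^B$ followed by a translation, which we undo in the same way with a constant field.

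Composing such moves, we see that $D$ acts trivially on $H_*(\Hc_J)$. So does any bounded family in $SL_2(\rr)$ in the disc version, and $(x,y)\mapsto(x/2,y)$ in the strip version. In the strip version the argument also works for $B=(\log\ell)\,x\dd_x$. Hence every class of the strip version comes from the disc version.

\subsection{Direct sums}

Let $\pi:J\to K$ be a map. A {\it placement} for $\Lambda\subset\Hc_J$ consists of intervals $(c_j-\ell_j,c_j+\ell_j)$ of the $y$-axis, disjoint within each fibre of $\pi$, such that $\ell$ is rapid, $\ell\ge10\delta$, $\delta=O(\ell^\infty)$, and $|c_j|+\ell_j\le l_{\pi(j)}$ for a rapid family $l$. One obtains a placement by putting intervals end to end. Translate $g_j$ by $(0,c_j)$ and take the product over each fibre. The product converges in every $C^r$-norm and defines a homomorphism $\Lambda\to\Hc_K$.

In the disc version, two placements $c,c'$ give the same image of $a$. To see this, take common $\ell$ and $l$, put $x_j=3l+c_j$, and move the centres along
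$$(0,c_j)\to(x_j,c_j)\to(x_j,3l)\leftarrow(x_j,c'_j)\leftarrow(0,c'_j)\ .$$
Each of the four moves takes place in disjoint lanes of width $2\ell_j$. In the $j$-th lane let $h$ translate by a step between $3\delta_j$ and $6\delta_j$, cut off at scale $\ell_j$. Its $C^r$-norm there is $O(\delta_j\ell_j^{-r})$, so (\ref{wire}) applies. In the strip version the same conclusion holds once $\Lambda$ contains a homology from $a$ to a class of the disc version.

We thus have well defined maps $\pi_*:H_*(\Hc_J)\to H_*(\Hc_K)$. They are functorial because placements can be composed, and additive for a partition of $J$ into two subsets.

\subsection{The sum of an infinite cycle}

A {\it rapid chain over} $K$ is a sum $\sum_{j\in J}\pm(\pi(j),\sigma_j)$, where $\pi:J\to K$ and the entries of the simplices $\sigma_j$ form rapid families. We regard it as an integer-valued function on pairs consisting of an index and a nontrivial simplex. These chains form a complex $C^{rap}(K)$, with a subcomplex $C^{th}(K)$ of thin chains. Taking components gives a chain map $e:C(\Hc_K)\to C^{th}(K)$.

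Let $d=2$ or $3$, and assume that $H_i(\Hc_J)=0$ for all $J$ and $0<i<d$. Given a thin family of simplices, let $\tau$ be the family of all their $i$-faces, with repetitions. By induction on $i<d$ we choose a finite chain $\mathsf h\tau$ of thin families with
$$\dd\mathsf h\tau=\tau-\mathsf h\dd\tau\ .$$
We require that the $j$-th component of each entry of $\mathsf h\tau$ depend only on $(\pi(j),\tau_j)$, and be trivial if $\tau_j$ is. To arrange this, start with any filling, and choose a rapid $\eta$ which dominates, up to constants, the widths and all the norms of its entries. Among the indices carrying the same simplex, use throughout the component at which $\eta$ is smallest. This reindexing keeps the families thin, respects products, and fixes the right-hand side. It even removes the dependence on $\pi(j)$.

Summing the fillings shows that $H_i(C^{th}(K))=0$ for $i<d$. For a family $\sigma$ of $d$-simplices, $\hat\sigma=\sigma-\mathsf h\dd\sigma$ is a finite cycle. If $\sigma^\pm$ are the positive and negative terms of a thin $d$-cycle $c$, put
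$$\Sigma c=\pi_*[\hat\sigma^+]-\pi_*[\hat\sigma^-]\in H_d(\Hc_K)\ .$$
Terms which cancel in $c$ are matched by a bijection over $K$, so they cancel here by 2.4. The result does not depend on $\mathsf h$. Indeed the same induction gives a homotopy between two choices on faces of dimension less than $d-1$. On the $(d-1)$-faces it leaves a $d$-cycle whose components depend only on the face, and these contributions cancel because $\dd c=0$. It follows that $\Sigma$ kills boundaries, commutes with $\pi_*$, and satisfies $\Sigma e(z)=[z]$. By 2.3 it is invariant under $D$.\\

We now extend $\Sigma$ to rapid cycles. Let a rapid family $\sigma$ be $O(\delta^\infty)$ and take $2^{-m}\approx\delta$. Then $D^m\sigma$ is thin, $\sum_{i<m}D^i\sigma$ is rapid, and
$$\sigma=D^m\sigma+(1-D)\sum_{i<m}D^i\sigma\ .$$
A rapid chain $c$ has finite support on each orbit of $D$, since along an orbit the $C^2$-norms are unbounded in one direction and the supports in the other. So $1-D$ is injective. Cutting $c$ along its level sets, we write it as a sum of segments $\pm(\sigma+D\sigma+\dots+D^i\sigma)$ whose first terms occur in $(1-D)c$ without cancellation. Widths decrease geometrically along a segment, so $c$ is thin if $(1-D)c$ is. Consequently
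$$\bar C:=C^{rap}/(1-D)=C^{th}/(1-D)\ ,\qquad H_d(\bar C)=H_d(C^{th})/(1-D)\ ,$$
and $\Sigma$ is defined on $H_d(\bar C)$, in particular on rapid cycles. It has three further properties.\\

\noindent i) The disc version is invariant under bounded families $(A_k)$ in $SL_2(\rr)$. This follows from 2.3, as they commute with $D$.\\
ii) The two versions agree on rapid cycles, after inclusion of one group $\Hc_K$ in the other. Indeed both are invariant under the homothety $D'$ of ratio $1/2$. Every rapid cycle is homologous to $c'+(1-D')c''$, where $c'$ is a thin cycle of the disc version, and $c''$ is a cycle by injectivity.\\
iii) The strip version is invariant under $q^0_k=\exp(f_k(x)\dd_x)$ if all the norms $\|f_k\|_r$ are rapid. For $q^0$ commutes with $D$ and with placements over $K$, and on a finitely generated subgroup of $\Hc_K$ it agrees with an inner automorphism, obtained by cutting off the field.

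\subsection{A vanishing formula}

Here $d=3$, so we assume that $H_2(\Hc_J)=0$ for all $J$. A {\it plane wave} is a field $\xi(p)=f(\langle\mathbf n,p\rangle)\mathbf v$ with $|\mathbf n|=1$, $\langle\mathbf n,\mathbf v\rangle=1$ and $|\mathbf v|\le2$. Let $w$ be a finite 2-cycle of rapid families indexed by $K$, and $V$ a rapid chain over $K$ with $\dd V=e(w)$. Let $\xi_k$ be plane waves of size at most $\eta_k/2$, where $\eta_k\le1$. Let $\chi_k$ be cutoff functions with uniformly bounded supports, equal to 1 within distance $\eta_k$ of the support of $w_k$. Assume that the norms of $w$, $\xi$ and $\chi\xi$ remain rapid after division by any power of $\eta$. With $q=e^{\chi\xi}$ and $q^0=e^\xi$, we claim that the sum over all of $K$ satisfies
\begin{equation}
\Sigma\big(q\times w+(1-q^0)V\big)=0\quad\mbox{in } H_3(G)\ .\label{van}
\end{equation}

By i) and ii) we may assume that $\xi=f(x)\dd_x$ and use the strip version. Choose a rapid $\delta\le\eta$ for which the data are $O(\delta^\infty)$. Let $q',w'$ be the conjugates of $q,w$ by $D^m$, with $2^{-m}\approx\delta$. They are thin, so $w'=\dd v$ for a finite chain $v$ of $\Hc_K$. In $\bar C$ our cycle equals
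$$e\big(q'\times w'+(1-q^0)v\big)+(1-q^0)\big(V-e(v)\big)\ .$$
Since $V-e(v)$ is a cycle of $\bar C$, the second term has sum zero by iii). Cut off $\xi$ so as to get $q''\in\Hc_K$ which agrees with $q^0$ near the supports of $v$ and $q'$. By (\ref{prism}) the first term is homologous to $t\times w'$, where $t=q''^{-1}q'$. Now $t$ is $O(\delta^\infty)$, and it is isotopic to 1 through maps which are the identity within a distance of order $\delta^2$ of the support of $w'$. By (C) it is a product of commutators in the centralizer of the entries of $w'$. So the Pontrjagin product $t\times w'$ is a boundary, which proves (\ref{van}).

\section{The linearized problem}

In this section, tensor products and Lie algebra homology are algebraic and taken over $\qq$.

\subsection{Affine vector fields}

Let $\af$ be the Lie algebra of affine vector fields of the plane with rational coefficients. If $\Mc$ is a module over the Weyl algebra $\qq[x,y,\dd_x,\dd_y]$, then $\af$ acts on $L(\Mc)=\Mc\dd_x\oplus\Mc\dd_y$ by the Lie derivative. We claim that
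\begin{equation}
H_*(\af,L(\Mc))=0\ ,\qquad H_*(\af,L(\Mc)\otimes L(\Mc'))=0\ .\label{acyc}
\end{equation}
Use the Hochschild-Serre spectral sequence for the ideal of translations. With two factors, take the variables $p=p_1$ and $u=p_2-p_1$. The homology of the translations is computed by the de Rham complex in $p$, twisted by $\Lambda^2\qq^2$. By Cartan's formula, a matrix $B\in\mathfrak{gl}_2$ acts on it by $(Bu)\cdot\dd_u-\mathrm{tr}B$, together with $-B$ on each vector index.

With one factor the identity matrix thus acts by $-3$, and the homology vanishes. With two factors it acts by $E-4$, where $E=u\cdot\dd_u$, so $E=4$ on the homology of $\mathfrak{gl}_2$. In the Weyl algebra of $u$, the Casimir element of $\mathfrak{sl}_2$ equals $E(E+2)$. On homology it must agree with the Casimir element on $\qq^2\otimes\qq^2$, whose eigenvalues are 0 and 8. Since $4\cdot6$ is neither, (\ref{acyc}) follows.

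\subsection{Homology in degrees one and two}

Let $\Rc$ be a commutative $\qq[x,y]$-algebra, not necessarily unital, with commuting derivations extending $\dd_x,\dd_y$. Assume that it has {\it local units}: for finitely many $f_i$ there is $\chi\in\Rc$ with $\chi f_i=f_i$ and $f_i\,d\chi=0$. Put $L=L(\Rc)$. On any finite set, $P\in\af$ acts as the inner derivation $\chi P$. So $\af$ acts trivially on $H_*(L)$, and (\ref{acyc}) gives $H_1(L)=0$. The space of 2-cycles is then the kernel of a surjection of $\af$-acyclic modules, hence acyclic. Therefore $H_2(L)=0$.

Let $\tau$ be an injective operator on $\Rc$ commuting with the multiplications and derivations. We also need that
\begin{equation}
H_2(\tau^4L)\to H_2(\tau L)\quad\mbox{is zero.}\label{four}
\end{equation}
Let $c$ be a 2-cocycle on $\tau L$ and put $b(X,Z)=c(X,\tau Z)-c(\tau X,Z)$. This form is symmetric. Subtracting the cocycle identities for $(X,Y,\tau Z)$ and $(\tau X,Y,Z)$ shows that it is invariant. Hence
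$$b(\tau^iPX,Z)+b(X,\tau^iPZ)=0\ ,\qquad P\in\af\ ,\quad i=1,2\ .$$
Comparing the two cases gives $b(\tau^2PX,Z)=b(\tau PX,\tau Z)$. It follows that $b(\tau X,\tau Z)$ is an $\af$-invariant form on $\tau L$, so it vanishes by (\ref{acyc}). Thus $c(\tau^iX,\tau^jZ)$ depends only on $i+j$ when $X,Z\in L$ and $i,j\ge2$. The cocycle identity for $(\tau^2X,\tau^2Y,\tau^4Z)$ now says that $c(\tau^4X,\tau^4Z)$ is a cocycle on $L$. It vanishes on cycles, which proves (\ref{four}).

\section{The homology of $G$ in low degrees}

\subsection{Scales}

Fix an increasing sequence $\kappa_r\ge r+2$ which exceeds $k_r$ and the constants in the usual $C^r$ inequalities for interpolation, products, cutoffs and Fourier series. Let $\mu=\mu(\la)$ be a nondecreasing integer function tending to infinity, so slowly that
$$\mu(\la^2)\le\mu(\la)+1\ ,\qquad\kappa_{\mu^2}\le\log\la$$
for large $\la$. Put $\ep=\la^{-\mu}$, $s=\mu^2$ and $Q_R=[-R,R]^2$, and let $1\le R\le2$. A diffeomorphism or a vector field $g$ is {\it $n$-moderate} at $(\la,R)$ if it is supported in $Q_{R+n/\la}$, has size at most $\ep^{1/n}$, and
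\begin{equation}
\|g\|_r\le\kappa_r^{\,n+\sqrt{\log\la}}\ \ep^{-n}\la^{r(1+n/\mu)}\qquad\mbox{for all } r\ .\label{mod}
\end{equation}
A chain is $n$-moderate if its entries are.

Fix $n$ and let $\la$ be large. Interpolation between $C^0$ and $C^s$ gives $\|g\|_r\le\ep^{1/2n}$ for each fixed $r$. Moreover (\ref{mod}) implies the same inequality with $(\la^2,1)$ in place of $(\la,n)$: directly for $r\ge s$, and by interpolation for $r\le s$. So if $g$ has size at most $\la^n\ep^3$, it is 1-moderate at $(\la^2,R+n/\la)$.

A pair $(q,w)$ is {\it special} if $w$ is a 2-cycle of mass at most $n$, supported in a square $Q_{R'}$ with $R\le R'\le R+n/\la$, and $q=e^{\chi\xi}$. Here $\xi$ is a sinusoidal plane wave of frequency at most $\la^2$ and size at most $\ep^{1/n}$, the field $\chi\xi$ is $n$-moderate, and $\chi=1$ on $Q_{R'+1/\la}$. One step of the iteration is the following.

\begin{proposition}
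There is an absolute constant $A\ge3$ such that for every $m$ there is an $n$ with the following properties, for all $\la\ge n$ and all $R$.\\
a) Every $m$-moderate 2-cycle is of the form $\dd v+w'$, where the entries of $w'$ have size at most $\ep^A$.\\
b) Every $m$-moderate 3-chain whose boundary has entries of size at most $2\ep^A$ is of the form
$$\dd b+u+\sum q_i\times w_i+(1-\rho)u'\ ,$$
where the pairs $(q_i,w_i)$ are special and the entries of $u$, $w_i$, $\dd u'$ have size at most $\la^n\ep^3$.\\
All these chains are $n$-moderate, and their total mass is at most $\la^n$ times that of the given chain.
\end{proposition}

The proof occupies 4.2 to 4.4. The shifts of the index $A$ made there are absolute, and $A$ is chosen to accommodate them. If the statement failed for some $m$, we could choose a counterexample for each $n$ and take their ultraproduct. So we may assume that $\la$ is infinite and that all objects are internal, and we must find a standard $n$. Exponents $a,A,B$ and the constants in $O(\cdot)$ are standard, and ``finite'' means standard finite.

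A {\it short} sum is an internal sum of $\la^{O(1)}$ terms. A set is {\it $\sigma$-internal} if it is a countable union of internal sets. By saturation, an internal subset of such a union lies in a finite subunion. Thus if each member of an internal family admits a construction with standard bounds, these can be chosen internally with one common bound.

\subsection{Nilpotent quotients}

Let $\Oc$ be the ring of internal smooth functions supported in $Q_{R+O(1/\la)}$ such that
\begin{equation}
\|f\|_0\le\la^n\ ,\qquad\|f\|_{s-n}\le\ep^{-n}\la^s\label{ring}
\end{equation}
for some standard $n$. By interpolation, all derivatives of standard order are at most $\la^{O(1)}$. So $\Oc$ is as in 3.2, with cutoffs at scale $1/\la$ as local units. Put $L_a=\ep^aL(\Oc)$ and $L=\bigcup_{a>0}L_a$. Expand a field of $L$ in Fourier series on $Q_3$, truncate at frequency $\la^{1+j/\mu}$, and multiply by a cutoff. For any given $B$, the error lies in $L_B$ when the standard integer $j$ is large. The result is a short sum of moderate fields $\chi\xi$, with $\xi$ a sinusoidal plane wave.

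By (\ref{tame}) the moderate diffeomorphisms form a group $\Gc$. Let $\Gc_a$ be the normal subgroup of elements of size at most $\la^{O(1)}\ep^a$. The approximation just described and Taylor's formula for flows identify $\Gc/\Gc_A$ with the Campbell-Hausdorff group of the locally nilpotent Lie algebra $L/L_A$. In positive degrees, the integral homology of such a group is naturally that of its Lie algebra over $\qq$ (\cite{Pi}; \cite{SW}, Theorem 5.11).

Section 3 gives $H_1(L)=H_2(L)=0$, and we need a formula for this. Fix $0<a\le1/8$ and a square $S=Q_{R+n/\la}$. Adjoin to $\Oc$ the differential polynomials without constant term in the components of two indeterminate fields, with coefficients in $\Oc|_S$. This ring again has local units. Apply 3.2 to it with $\tau=\ep^a$, keep the multilinear parts, and substitute actual fields supported in $S$. We obtain additive maps
$$\theta_1:L_{8a}(S)\to\Lambda^2L_{4a}\ ,\qquad\theta_2:\Lambda^2L_{4a}(S)\to\Lambda^3L_a\ ,$$
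given by finite formulas in differential operators, with $\dd\theta_1=1$ and $\dd\theta_2+\theta_1\dd=1$. If an argument lies in $L_{A+1}$, each term of the result has a factor in $L_A$. Hence $H_2(L/L_{A+1})\to H_2(L/L_A)$ is zero, and the image of $H_3(L/L_{A+1})$ in $H_3(L/L_A)$ comes from $H_3(L)$.

Next apply (\ref{carry}) with $t\in\Gc_{2A}$, $h=e^{X/N}$ and $N=\lceil\ep^{-A}\rceil$, where $X$ is moderate. By (\ref{tame}), $h$ and $P$ lie in $\Gc_A$. So $\Gc$ acts trivially on the image of $H_1(\Gc_{2A})$ in $H_1(\Gc_A)$. Consider now the relative Serre spectral sequences
$$E^2_{ij}=H_i\big(B(\Gc/\Gc_A),pt\,;H_j(\Gc_A)\big)\Longrightarrow H_{i+j}(\Gc,\Gc_A)$$
as an inverse system in $A$. The column $i=0$ vanishes. By the preceding remarks and universal coefficients, the terms with $i\le2$ and $j\le1$ are pro-zero. So $H_1(\Gc,\Gc_A)$ and $H_2(\Gc,\Gc_A)$ are pro-zero, and
\begin{equation}
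E^2_{12}\to H_3(\Gc,\Gc_A)\to H_3(L/L_A)\to0\label{pro}
\end{equation}
is pro-exact. The image of $E^2_{12}$ is generated by the prisms $g\times w$, with $g\in\Gc$ and $w$ a finite 2-cycle of $\Gc_A$.

Given $B$, we can therefore choose finite chains $\mathsf h\sigma$ for the edges, and then for the triangles, of the given chain, so that $\sigma-\dd\mathsf h\sigma-\mathsf h\dd\sigma$ has entries in $\Gc_B$. Saturation makes this uniform and proves a). In case b) we can take $\mathsf h=0$ on the boundary of the given chain. That chain is then a sum of terms $\sigma-\mathsf h\dd\sigma$. So it suffices to treat a {\it finite} 3-chain with boundary in $\Gc_B$, for a large absolute constant $B$.

\subsection{A trilinear form}

Let $\Nc$ be the group of short chains $\dd b+u+\sum q_i\times w_i$ with $b,u,q_i,w_i$ as in b) and all sums short. It is $\sigma$-internal, stable under $\rho$, and closed under short sums. Let $\mathcal E$ be the group of short 3-chains of $\Gc$ modulo $\Nc$.

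If $w$ is a finite 2-cycle of $\Gc_3$, then $g\times w\in\Nc$. Indeed, by Fourier expansion of $g-\id$, an element of $\Gc_a$ is a short product of flows $e^{\chi\xi}$ modulo $\Gc_{2a}$. We take $\chi=1$ on a square containing the $3/\la$-neighbourhood of the supports of $g$ and $w$. After finitely many repetitions the remainder lies in $\Gc_3$, and (\ref{prism}) gives the assertion.

By (\ref{pro}) we obtain a $\rho$-equivariant homomorphism
$$\zeta:H_3(L)\to\mathcal E\ .$$
For a suitable absolute $B$ it vanishes on the cycles which are zero modulo $L_B$, and its image contains all finite chains with boundary in $\Gc_B$. Its graph, as a relation between formal sums and chains, is $\sigma$-internal. The reason is that an equality of classes in $H_3(L/L_A)$ is witnessed by a homomorphism from one of the countably many finite-dimensional nilpotent Lie algebras over $\qq$. It remains to prove
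\begin{equation}
\zeta(\rho z)=-\zeta(z)\ ,\label{odd}
\end{equation}
for then $\zeta(z)=(1-\rho)\zeta(z/2)$, which is b).\\

Let $\beta$ be any tri-additive map from $L^3$, or $L_a(S)^3$, to $\mathcal E$. Suppose that its graph is $\sigma$-internal and that it vanishes on $L_B^3$ for some $B$. We claim that $\beta$ is {\it balanced}: a real scalar $t$ with $|t|\le1$ can be moved from one argument to another. Choosing internal representatives and telescoping shows that $\beta$ is additive for short sums. In the same way a factor $2^{-j}$ can be moved if $j=O(\log1/\ep)$, since this is less than $\la$. In particular $\beta$ vanishes as soon as one argument lies in $L_{3B}$. Expanding $t$ in base 2 up to an error $\ep^{3B}$ proves the claim.

This applies to $\beta=\zeta\circ(1-\theta_2\dd)$. We deduce that $\zeta(Pz)=0$ for $P\in\af$ and every cycle $z$. To see this, choose $S$ large and $a$ small. Put $P'=\ep^{4a}\chi P$, and let $z'$ be obtained by dividing the first factor of each term of $z$ by $\ep^{4a}$. Cartan's formula expresses $P'z'$ through a boundary and $P'\wedge\dd z'$. As $\beta$ is balanced, $\beta(P'z')=\zeta(Pz)$, and $\beta(P'\wedge\dd z')$ is an additive function of $\dd z=0$.

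Write $Z_i$ for the cycles of $L$. The module $\Lambda^3L/Z_3\cong Z_2$ is $\af$-acyclic, so $Z_3$ and $\Lambda^3L$ have the same coinvariants. Hence $\zeta$ extends uniquely to an $\af$-invariant map
$$\om:\Lambda^3L\to\mathcal E\ ,$$
again with $\sigma$-internal graph. Let $T\in\Lambda^3L_{4B}$. The 2-cycles of $L_{4B}$ also form an acyclic module. So (\ref{four}) gives $P_i\in\af$ and $T_i\in\Lambda^3L_B$ such that $T-\sum P_iT_i$ is a cycle. Thus $\om(T)=0$, and $\om$ is balanced.

The form $\om$ is also {\it local}: $\om(X,Y,Z)=0$ if the support of $X$ is at distance at least $1/\la$ from those of $Y$ and $Z$. Indeed let $L',L''$ consist of the fields of $L$ supported within $c/\la$ of these two sets, for some standard $c<1/2$. They commute, and they are perfect by 3.2. So the complex $\Lambda^{>0}L'\otimes\Lambda^{>0}L''$ has no homology in degrees at most 3. Its chains of degree 3, modulo boundaries, therefore form the module $L'\otimes L''$. By (\ref{acyc}) this has no $\af$-coinvariants.

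\subsection{Action of the reflection}

Consider the kernels $T(p_1,p_2,p_3)$ with values in $(\rr^2)^{\otimes3}$ such that, for some $a>0$, $\ep^{-a}T$ satisfies (\ref{ring}) and the support condition in each variable. Up to an error of size $\ep^B$, for any $B$, such a kernel is a short sum of products $X\otimes Y\otimes Z$. If the kernel of a short sum of products has size at most $\ep^B$ with $B$ large, then $\om$ vanishes on that sum. One sees this by expanding all the fields in the same truncated Fourier series and collecting the scalars in the first argument. So $\om$ extends to kernels, and remains additive for short sums and $\af$-invariant.

Put $p=p_1$ and $u=(p_2-p_1,p_3-p_1)$. If three points have diameter at least $10/\la$, one of them is at distance at least $5/\la$ from the other two. By locality and a short partition of unity, $\om(T)$ depends only on the restriction of $T$ to $|u|\le20/\la$. By translation invariance and the Poincar\'e lemma on a square, it depends only on the restriction to this ball of
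$$\bar T(u)=\int T(p,u)\,dp\ .$$
The Euler field acts on $\bar T$ as $u\cdot\dd_u-5$. If the 5-jet of $\bar T$ at the origin vanishes, then
$$\bar T=(u\cdot\dd_u-5)\int_0^1t^{-6}\,\bar T(tu)\,dt\ ,$$
and the integral again satisfies our estimates. So $\om$ factors through the $\mathfrak{gl}_2$-coinvariants of the space of 5-jets. On these jets the action of $\mathfrak{gl}_2$ comes from the finite-dimensional algebraic representation
$$\bar T(u)\mapsto(\det g)\,g^{\otimes3}\,\bar T(g^{-1}u)\ ,\qquad g\in GL_2\ .$$
The algebraic group $GL_2$ is connected, so it acts trivially on the coinvariants. But the geometric action of $\rho$ on $\bar T$ has the factor $|\det\rho|$ in place of $\det\rho$. Hence $\om(\rho T)=-\om(T)$. This proves (\ref{odd}) and Proposition 1.

\subsection{Passage to the limit}

With its usual topology, $G$ is contractible \cite{Sm}. So $BG$ has the homology of the smooth singular complex of that topological group modulo translations. By barycentric subdivision, every class is represented by cycles whose entries have a fixed compact support and tend to 1 in $C^\infty$. After a homothety and a choice of the $\kappa_r$, a given class thus has a 1-moderate representative at $(\la_0,1)$, with $\la_0$ as large as we wish. We iterate at the scales $\la_{j+1}=\la_j^2$, and the squares stay inside $Q_2$. The chains produced at step $j$ have mass $O(\la_j^{C})$ for a fixed $C$. For each $r$, their entries eventually have $C^r$-norm at most $\ep(\la_j)^{1/2n}$. Their sum is therefore rapid, and remains so when the norms are multiplied by any fixed power of $\la_j$.

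Let first $w$ be a finite 2-cycle of $\Hc_K$. Number the indices by decreasing size. For suitable $\kappa_r$ and sufficiently slow $\mu$, all but finitely many $w_k$ are 1-moderate at $(k,1)$, after a fixed homothety. Iterate a) from these scales, and treat the remaining indices by subdivision. Since $\mu(k)\to\infty$, we get $e(w)=\dd V$ with $V$ rapid over $K$. Section 2.5 with $d=2$ gives $[w]=\Sigma e(w)=0$. So $H_2(\Hc_K)=0$, and section 2 applies with $d=3$.

Let now $z$ be a 1-moderate 3-cycle. Starting from $u_0=z$, we construct 1-moderate chains $u_j$ with
$$\dd u_j=\sum_i(1-\gamma_i)w_{ij}\ .$$
Here the $w_{ij}$ are 1-moderate 2-cycles, and each $\gamma_i$ is $\rho$ or the diffeomorphism of a special pair from an earlier step. Use a) to write $w_{ij}=\dd v_{ij}+w_{i,j+1}$, working for each $i$ in the square supporting $w_{ij}$. By (\ref{tame}) and 4.1, the chain $u_j-\sum(1-\gamma_i)v_{ij}$ is $m$-moderate for a fixed $m$. Its boundary satisfies the hypothesis of b), so
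$$u_j-\sum_i(1-\gamma_i)v_{ij}=\dd b_j+u_{j+1}+\sum_{\rm new}q_i\times w_i+(1-\rho)u'_j\ .$$
Adding the new pairs $(q_i,w_i)$ and $(\rho,-\dd u'_j)$ to the list completes the step. Summing over $j$ we obtain
$$z=\dd b+\Phi+(1-\rho)u'\ ,\qquad\Phi=\sum_i\big(q_i\times w_i+(1-q_i)V_i\big)\ ,$$
where $b$ and $u'$ are rapid, $V_i=\sum_jv_{ij}$, and $\dd V_i=w_i$.

If the pair $(q_i,w_i)$ appeared at the scale $\la$, the support of $V_i$ exceeds its square $Q_{R'}$ by only $O(\la^{-2})$. So $q_i$ acts on $V_i$ as the flow of the uncut plane wave. The $w_i$ have bounded mass and hence finitely many combinatorial types. Those of one type form a finite cycle of rapid families, to which (\ref{van}) applies. Thus $\Sigma\Phi=0$, and likewise $\Sigma\rho\Phi=0$. Applying $1+\rho$ and then $\Sigma$ gives $[z]+[\rho z]=0$. We have established

\begin{theorem}
The groups $H_1(G)$ and $H_2(G)$ vanish, and $\rho$ acts on $H_3(G)$ by $-1$.
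\end{theorem}

\section{Application to plane fields}

\subsection{The fibre of $B\Gamma_2\to BO_2$}

The theorem of Mather-Thurston \cite{T1,M2}, together with \cite{Sm}, says that the flat bundle over $BG$ defines a homology isomorphism $BG\to\Omega^2F$. Since $F$ is 3-connected, Theorem 1 and the Hurewicz theorem give $\pi_4(F)=0$ and $\pi_5(F)=H_3(G)$. Conjugation by $\rho$ corresponds to reflecting both the plane and the framing of the normal bundle. The first operation acts on $\pi_3(\Omega^2F)$ by $-1$, and the second is the monodromy of the fibration. Consequently
\begin{equation}
F\mbox{ is 4-connected, and }\pi_1(BO_2)\mbox{ acts trivially on }\pi_5(F)\ .\label{fib}
\end{equation}

\subsection{The lifting problem}

Let $Z$ be the homotopy fibre of $p_1^2:BO_2\to K(\qq,8)$. Let $\Delta\subset O_2$ be the discrete group generated by $\rho$ and the rotations of finite order, and put $Y=B\Delta$. The linear action of $\Delta$ on the plane lifts $Y\to BO_2$ to $B\Gamma_2$. Since $Y$ is rationally acyclic, this map also lifts to $Z$. We regard $(Z,Y)$ as a CW pair and try to extend the first lift from $Y$ to $Z$.

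We have $\pi_1(Z)=\zz/2$. The double covers $\tilde Z$ and $\tilde Y=B(\qq/\zz)$ map to $\cp^\infty$ with fibres $K(\qq,7)$ and $K(\qq,1)$. So the pair $(\tilde Z,\tilde Y)$ has no homology with finite coefficients. Rationally $\tilde Z$ is $\cp^3$ and $\tilde Y$ is acyclic. The only nonzero integral homology groups of this pair are therefore
$$H_2=\qq^-\ ,\qquad H_4=\qq^+\ ,\qquad H_6=\qq^-\ ,$$
where the sign gives the action of $\rho$. The relative chain complex is quasi-isomorphic to its rationalization, hence to its homology, as a complex of $\zz[\rho]$-modules. Moreover $\qq^\pm$ is the direct limit of copies of $\zz[\rho]$ under the maps $m(1\pm\rho)$, $m=1,2,\dots$ So it has projective dimension one, and for any local system $\Pi$,
$$H^k(Z,Y;\Pi)=\mathrm{Hom}_{\zz[\rho]}(H_k,\Pi)\oplus\mathrm{Ext}^1_{\zz[\rho]}(H_{k-1},\Pi)\ .$$
We draw three conclusions.\\

\noindent i) These groups vanish for $k>7$. By obstruction theory, every map from a finite complex to $Z$ deforms into the relative 7-skeleton.\\
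ii) By (\ref{fib}), $H^6(Z,Y;\pi_5F)=\mathrm{Hom}_{\zz[\rho]}(\qq^-,\pi_5F)=0$. As $F$ is 4-connected, the lift on $Y$ extends to the relative 6-skeleton.\\
iii) If $Z'\subset Z$ is obtained from $Y$ by attaching finitely many cells, the restriction $H^7(Z,Y;\Pi)\to H^7(Z',Y;\Pi)$ is zero. Indeed the chain complex of $(\tilde Z',\tilde Y)$ is finitely generated and free. Its map to the homology of $(\tilde Z,\tilde Y)$ thus factors through a stage of the direct limit, which is a free complex concentrated in even degrees.\\

Let $\nu$ be a real vector bundle of rank 2 over a finite complex $M$, satisfying (\ref{bott}). Then $p_1(\nu)^2$ vanishes rationally, so the classifying map of $\nu$ factors through $Z$. By i) and compactness it factors through a subcomplex $Z'$ as in iii), of relative dimension at most 7. By ii) we have a lift on the relative 6-skeleton of $Z$. The obstruction to extending it is a class in $H^7(Z,Y;\pi_6F)$, whose restriction to $Z'$ vanishes by iii). So $Z'$ lifts to $B\Gamma_2$, and hence so does $M$. The converse is Bott's theorem. This proves

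\begin{theorem}
A real vector bundle $\nu$ of rank 2 over a finite complex is the normal bundle of a smooth Haefliger structure if and only if $p_1(\nu)^2=0$ in real cohomology.
\end{theorem}

Combining this with the theorem of Thurston \cite{T2} recalled in the introduction, we get

\begin{theorem}
A plane field of codimension two on a closed manifold $M$, with normal bundle $\nu$, is homotopic to the tangent field of a $C^\infty$ foliation if and only if $p_1(\nu)^2=0$ in $H^8(M;\rr)$.
\end{theorem}

Finiteness was used in iii), and we make no claim for infinite complexes.

\subsection{Projective spaces}

By Theorem 3, every plane field of codimension two on a closed manifold whose fourth or eighth Betti number is zero is homotopic to a foliation. This covers all closed manifolds of dimension at most 7, and all real projective spaces.

Suppose that $\cp^m$ carries a foliation of real codimension two. Its normal bundle has Euler class $a\alpha$, where $\alpha$ generates $H^2$. We have $a\ne0$ because the Euler characteristic is nonzero, so (\ref{bott}) forces $m\le3$. For $m=2$, a splitting of the tangent bundle into two plane bundles would express the Pontrjagin number 3 as a sum of two squares, which is impossible. For $m=3$, Theorem 3 applies to the holomorphic contact distribution. Hence $\cp^m$, $m\ge2$, admits a smooth foliation of real codimension two if and only if $m=3$.

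\begin{thebibliography}{99}

\bibitem{B} Bott R.: On a topological obstruction to integrability, {\it Proc. Sympos. Pure Math.} {\bf 16} (1970) 127-131.

\bibitem{BH} Bott R., Heitsch J.: A remark on the integral cohomology of $B\Gamma_q$, {\it Topology} {\bf 11} (1972) 141-146.

\bibitem{GF} Gelfand I. M., Fuchs D. B.: Cohomologies of the Lie algebra of tangent vector fields of a smooth manifold, {\it Funct. Anal. Appl.} {\bf 3} (1969) 194-210.

\bibitem{H} Haefliger A.: Homotopy and integrability, Lecture Notes in Math. {\bf 197}, Springer (1971) 133-163.

\bibitem{HRT} Haller S., Rybicki T., Teichmann J.: Smooth perfectness for the group of diffeomorphisms, {\it J. Geom. Mech.} {\bf 5} (2013) 281-294, arXiv:math/0409605.

\bibitem{Hu} Hurder S.: Characteristic classes for flat Diff$(M)$-foliations, arXiv:2311.09160.

\bibitem{KM} Kotschick D., Morita S.: Signatures of foliated surface bundles and the symplectomorphism groups of surfaces, {\it Topology} {\bf 44} (2005) 131-149.

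\bibitem{M1} Mather J. N.: The vanishing of the homology of certain groups of homeomorphisms, {\it Topology} {\bf 10} (1971) 297-298.

\bibitem{M2} Mather J. N.: On the homology of Haefliger's classifying space. In: Differential topology, C.I.M.E. (1976).

\bibitem{N} Nariman S.: Stable homology of surface diffeomorphism groups made discrete, {\it Geom. Topol.} {\bf 21} (2017) 3047-3092.

\bibitem{P} Perrot D.: On the topological interpretation of gravitational anomalies, {\it J. Geom. Phys.} {\bf 39} (2001).

\bibitem{Pi} Pickel P. F.: Rational cohomology of nilpotent groups and Lie algebras, {\it Comm. Algebra} {\bf 6} (1978) 409-419.

\bibitem{Se} Sergeraert F.: Feuilletages et diff\'eomorphismes infiniment tangents \`a l'identit\'e, {\it Invent. Math.} {\bf 39} (1977) 253-275.

\bibitem{Sk} Skryabin S.: Degree one cohomology for the Lie algebras of derivations, {\it Lobachevskii J. Math.} {\bf 14} (2004) 69-107.

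\bibitem{Sm} Smale S.: Diffeomorphisms of the 2-sphere, {\it Proc. Amer. Math. Soc.} {\bf 10} (1959) 621-626.

\bibitem{SW} Suslin A., Wodzicki M.: Excision in algebraic $K$-theory, {\it Ann. of Math.} {\bf 136} (1992) 51-122.

\bibitem{T1} Thurston W.: Foliations and groups of diffeomorphisms, {\it Bull. Amer. Math. Soc.} {\bf 80} (1974) 304-307.

\bibitem{T2} Thurston W.: The theory of foliations of codimension greater than one, {\it Comment. Math. Helv.} {\bf 49} (1974) 214-231.

\bibitem{T3} Thurston W.: Existence of codimension-one foliations, {\it Ann. of Math.} {\bf 104} (1976) 249-268.

\bibitem{Ts} Tsuboi T.: On 2-cycles of $B\,$Diff$(S^1)$ which are represented by foliated $S^1$-bundles over $T^2$, {\it Ann. Inst. Fourier} {\bf 31}, no. 2 (1981) 1-59.

\bibitem{Z} Zusmanovich P.: The second homology group of current Lie algebras, {\it Ast\'erisque} {\bf 226} (1994) 435-452.

\end{thebibliography}
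\end{document}
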